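# Emergent Landau-Lifshitz dynamics and the exponent 3/2 in non-integrable spin field theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of the spin field theories with energy density $(\partial_x\mathbf m\cdot\partial_x\mathbf m)^n/2n$ show superdiffusion at low temperature even for $n\ge2$, where no nearby integrable point was known. We identify that point as the Landau-Lifshitz (LL) model, with a thermally generated stiffness. In units of the correlation length $\xi\propto\beta^{1/n}$ and the time $t_0\simeq\beta\xi$, the equilibrium dynamics converges as $\beta\to\infty$ to the same LL flow for every $n$. The variance of the transferred spin then lies between two constant multiples of $\xi^2(t/t_0)^{2/3}$, over arbitrarily many decades of time. We prove this for the Heisenberg chain, for every $n$ with a Hamiltonian cell cutoff, and for every $n$ on the nearest-neighbor lattice with vanishing noise. For the noiseless nearest-neighbor lattice with $n\ge2$, the result is conditional on one averaging property.

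*Introduction.—* In integrable isotropic chains, quantum or classical, spin spreads over a distance $t^{2/3}$, with a two-point function resembling that of the Kardar-Parisi-Zhang (KPZ) class [1–3]. Kinetic theory traces this to large, slow quasiparticles [4]. The exponent $z=3/2$ has recently been derived microscopically for the integrable spin-1/2 chain, using transfer matrices that commute exactly with the Hamiltonian [5]. Simulations find the same exponent over long times without integrability, notably in the cold classical Heisenberg chain [6–8]. We know of no proof for such chains.

Koterle, Prosen and Zhou [9] sharpened the puzzle by simulating unit spin fields with energy
$$H^{(n)}=\frac1{2n}\int(\partial_x\mathbf m\cdot\partial_x\mathbf m)^n\,dx .\tag{1}$$
The case $n=1$ is the integrable LL theory. For $n\ge2$ there are no harmonic spin waves, so cooling does not weaken the nonlinearity at the lattice scale. They nevertheless observed $z=3/2$. They asked whether a hidden integrable point is responsible, and argued against the LL model because its local charges are not conserved by the $n=2$ dynamics.

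We show that, for the cutoffs defined below, the hidden point is the LL model, and we prove $z=3/2$ with no logarithmic loss. Short-wavelength thermal fluctuations supply the stiffness that Eq. (1) lacks. The charges that emerge live on the scale $\xi$, and differ from the lattice-scale charges tested in Ref. [9].

For $n=1$, the existence of this continuum limit was raised as a problem in Ref. [10]. The related cubic Schrödinger equation with white-noise data on a circle is treated in Ref. [11]. We use neither these works nor Ref. [5].

*Models.—* Take unit spins $\mathbf m_x$, $|x|\le N$, with free ends, and set $e_x=|\mathbf m_{x+1}-\mathbf m_x|^2$. Group the bonds into consecutive cells of $R$ bonds, and let $\bar e_x$ be the mean of $e$ over the cell containing bond $x$. The Hamiltonian and its dynamics are
$$H=\frac1{2n}\sum_x\bar e_x^{\,n},\qquad \dot{\mathbf m}_x=\mathbf j_{x-1}-\mathbf j_x,\qquad \mathbf j_x=w_x\,\mathbf m_x\times\mathbf m_{x+1},\quad w_x=\bar e_x^{\,n-1}.\tag{2}$$
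Every $R$ reproduces Eq. (1) on slowly varying fields. The choice $R=1$ is the nearest-neighbor lattice, and $n=1$ is the Heisenberg chain.

Brackets denote the Gibbs average at inverse temperature $\beta$. Define a length, a stiffness and a time by
$$\xi=\frac2{\langle e\rangle},\qquad\kappa=\frac{\langle we\rangle}{\langle e\rangle},\qquad t_0=\frac{\xi^2}{\kappa}.\tag{3}$$
At low temperature $\xi\asymp\beta^{1/n}$ and $t_0\simeq\beta\xi$. For example, $\xi\simeq\sqrt{\pi\beta}$ when $n=2$ and $R=1$. We put $X=x/\xi$ and $\tau=t/t_0$, and write $\mathbf m_\tau(X)$ for the interpolated field.

We measure transport in two ways. The first is the rescaled spin transfer
$$\mathbf Q(\tau)=\xi^{-1}\int_0^{t_0\tau}\mathbf j_0\,dt .$$
In an infinite chain with a decaying correlator $C_m(x,t)=\langle\mathbf m_x(t)\cdot\mathbf m_0(0)\rangle$, one has $\xi^2\langle|\mathbf Q|^2\rangle=\sum_x|x|\,[C_m(x,t)-C_m(x,0)]$, which grows as $t^{1/z}$. The second is the autocorrelation of the magnetization $\mathbf M_\tau(I)=\int_I\mathbf m_\tau\,dX$ of an interval of length $\ell$,
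$$\mathcal C(\ell,\tau)=\langle\mathbf M_\tau(I)\cdot\mathbf M_0(I)\rangle/\langle|\mathbf M_0(I)|^2\rangle .$$

The deviation from LL dynamics is carried by the excess stress $\boldsymbol\eta_x=(w_x/\kappa-1)(\mathbf m_{x+1}-\mathbf m_x)$. We say that the stiffness self-averages if, for every test function $\varphi$ and every $\tau$,
$$\int_0^\tau d\tau'\sum_x\varphi(x/\xi)\,\boldsymbol\eta_x\to0\quad\text{in probability.}\tag{4}$$

We let $\beta\to\infty$ at fixed $n$, with $R\ll\beta^{1/n}\ll N$, in one of four regimes.

- **(i)** The dynamics (2) with $n=1$.
- **(ii)** The dynamics (2) with any $n$ and with $R\to\infty$, however slowly.
- **(iii)** Any $n$ and $R=1$, with weak noise in the spirit of Ref. [12]. The chain is cut into blocks of $K$ bonds. At rate $\nu/t_0$ per block, its interior spins are redrawn from the Gibbs measure given its two end spins. Here $K,\nu\to\infty$ slowly enough with $\beta$.
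- **(iv)** The dynamics (2) with any $n$ and $R$, assuming Eq. (4).

In regimes (i)–(iii) we prove Eq. (4). In regime (iii), for $n\ge2$, the local stiffness fluctuates by an amount comparable to its mean, and each block is redrawn only once in $\xi^2/\nu$ microscopic times $1/\kappa$.

*Analytical results.—* Write $\hat v=-\frac i2\mathbf v\cdot\boldsymbol\sigma$ for a vector $\mathbf v$.

**Theorem 1 (universality).** In regimes (i)–(iv), the fields $\mathbf m_\tau$ and transfers $\mathbf Q(\tau)$ at any finite set of times converge jointly in law, with all moments. The limit depends neither on $n$ nor on the regime. In it, each $\mathbf m_\tau$ is a stationary Brownian motion on the sphere, and $\mathbf m_\tau$ and $\mathbf Q(\tau)$ are measurable functions of $\mathbf m_0$. With $\mathbf j$ the limiting spin current, the linear system
$$\partial_X\Psi=\lambda\hat m\Psi,\qquad\partial_\tau\Psi=V\Psi,\qquad V=\lambda^2\hat m-\lambda\hat\jmath\tag{5}$$
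has an invertible weak solution for every complex $\lambda$.

For smooth fields and $\mathbf j=\mathbf m\times\partial_X\mathbf m$, Eq. (5) is the Lax pair [13] of the LL equation $\partial_\tau\mathbf m=-\mathbf m\times\partial_X^2\mathbf m$.

**Theorem 2 ($z=3/2$).** There are absolute constants $c,C>0$ such that the limit satisfies, for all $\tau,\ell\ge1$,
$$c\,\tau^{2/3}\le\langle|\mathbf Q(\tau)|^2\rangle\le C\,\tau^{2/3},\tag{6}$$
$$1-\mathcal C(\ell,\tau)\le C\,\tau^{2/3}/\ell,\qquad 1-\mathcal C(\ell,\tau)\ge c\ \text{ if }\ \tau\ge C\ell^{3/2}.\tag{7}$$

These limits have a consequence for a fixed, finite-range Hamiltonian.

**Corollary.** Fix $n$ and any $\Theta>1$. For every sufficiently large fixed $R$, and for $R=1$ if $n=1$, the dynamics (2) satisfies
$$\frac c2\Big(\frac t{t_0}\Big)^{2/3}\le\frac1{\xi^2}\Big\langle\Big|\int_0^t\mathbf j_0\,dt'\Big|^2\Big\rangle\le2C\Big(\frac t{t_0}\Big)^{2/3},\qquad t_0\le t\le\Theta t_0,$$
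once $\beta$, and then $N$, are large enough. The constants do not depend on $\Theta$.

Indeed, otherwise there would be a sequence of violations in regime (i) or (ii). This contradicts Eq. (6), because the convergence is uniform on bounded time intervals (Appendix B).

Theorem 1 says that $C_m(\xi X,t_0\tau)$ has a single limit for all $n$, with no fitted parameter. Theorem 2 then fixes the temperature dependence of the spreading length:
$$\xi\,(t/t_0)^{2/3}\ \asymp\ \beta^{-(2n-1)/(3n)}\,t^{2/3}.$$

The proof also identifies the conserved quantities. They are the logarithmic growths, across long intervals, of solutions of $\partial_X\psi=\lambda\hat m\psi$ at fixed nonreal $\lambda$. In the limit they change only through a flux at the two endpoints, whose size is bounded by Eq. (D2) independently of the length of the interval. The local LL charges diverge on Brownian fields and are dominated by the cutoff, so their non-conservation does not exclude LL dynamics on the scale $\xi$.

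The proofs are in the End Matter. We never compare lattice trajectories, which may separate exponentially during the $\xi^2$ microscopic times that make up $t_0$. We show instead that any limit satisfies Eq. (5), and that Eq. (5) with an equilibrium flux estimate determines the evolution. The lower bounds then follow from Galilean invariance, and the upper bounds from subharmonicity in $\lambda$.

*Conclusion.—* For the cutoffs treated here, the whole family (1) has the same low-temperature spin dynamics. It is integrable and superdiffusive with $z=3/2$, and no integrability of the lattice model is needed.

Several points remain open. We have not proved Eq. (4) for the noiseless chain with $R=1$ and $n\ge2$, although regime (iii) shows that a vanishing noise enforces it. The spectral discretization simulated in Ref. [9] is not among our cutoffs. The argument shows that the window $\Theta$ diverges but gives no rate. It also does not identify the scaling function with that of KPZ, or address energy transport.

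## End Matter

Throughout, $\|\cdot\|_p$ is the $L^p$ norm over the ensemble, and constants may change from line to line. They may depend on $n$, but those of Theorem 2 do not, because the limit does not.

### Appendix A: Statics and self-averaging of the stiffness

Under the area measure, $e_x$ is uniform on $[0,4]$. With free ends the bond lengths of different cells are therefore independent. Given all bond lengths, the chain is an isotropic random walk on the sphere.

If the constraint $e_x\le4$ is dropped, $\beta R\bar e^n/2n$ is Gamma distributed with shape $R/n$, and the ratios $e_x/R\bar e$ are independently uniform on a simplex. All moments of $\beta^{1/n}e_x$ are then bounded uniformly in $R$, so the constraint removes a probability per cell smaller than any power of $1/\beta$. Hence $\xi\asymp\beta^{1/n}$ and $\langle we\rangle\simeq2/\beta$, which gives $t_0\simeq\beta\xi$. The variables $\xi e_x$ and $u_x=w_x/\kappa$ have bounded moments, and $u_x\to1$ in every $L^p$ if $R\to\infty$.

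Given the bond lengths and the spins up to $x$, the next step has mean $-e_x\mathbf m_x/2$ and covariance $\frac12e_x(1-e_x/4)(1-\mathbf m_x\mathbf m_x^T)$. Since $R\ll\xi$, we have $\sum_{0\le x<\xi X}e_x/2\to X$. By the martingale invariance principle, the field at a fixed time converges locally uniformly in law to the stationary solution of
$$d\mathbf m=d\mathbf Z-\mathbf m\,dX,\tag{A1}$$
where $\mathbf Z$ is a martingale with covariation $(1-\mathbf m\mathbf m^T)\,dX$. We call this a *Brownian field*.

The rescaled current $\mathbf J_x=u_x\mathbf m_x\times\mathbf m_{x+1}$ is a martingale difference. If $\mathbf f_x$ depends only on the spins up to $x$, Burkholder's inequality gives
$$\Big\|\sum_x\mathbf f_x\cdot\mathbf J_x\Big\|_p^2\le C_p\,\xi^{-1}\sum_x\|\mathbf f_x\|_\infty^2 .\tag{A2}$$
Splitting each step into its mean and a martingale difference likewise gives $\|\sum_x\varphi(x/\xi)\boldsymbol\eta_x\|_2\le C_\varphi\|u-1\|_4$ for bounded $\varphi$ of compact support. This proves Eq. (4) in regimes (i) and (ii).

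In regime (iii), replace $\varphi$ by a constant on each block, at a cost $O(K/\xi)$. Let $\boldsymbol\zeta$ be the sum of $\boldsymbol\eta_x$ over a block, and $\bar{\boldsymbol\zeta}$ its conditional mean given the end spins.

A stationary Markov process whose generator has symmetric part $\mathcal S$ obeys $\|\int_0^\tau f\,d\tau'\|_2^2\le C\tau\langle f,(-\mathcal S)^{-1}f\rangle$ [14]. Here $\mathcal S$ is the noise, and each $\boldsymbol\zeta-\bar{\boldsymbol\zeta}$ is an eigenfunction with eigenvalue $-\nu$. These terms contribute $O(\tau/\nu)$ to the mean square of Eq. (4).

The definition of $\kappa$ gives $\langle(u-1)e\rangle=0$, so the $\bar{\boldsymbol\zeta}$ of different blocks are orthogonal. Their contribution is $O(\tau^2\,\xi\|\bar{\boldsymbol\zeta}\|_2^2/K)$, and it remains to show that this vanishes.

Fix $K$ and the left end spin, and use tangent-plane coordinates multiplied by $\xi^{1/2}$. As $\beta\to\infty$, the joint density of the steps converges pointwise, hence in $L^1$. The limit describes independent planar steps with density $p(\mathbf r)\propto e^{-\mathrm{const}\,|\mathbf r|^{2n}}$ and unit covariance, and $\xi^{1/2}\boldsymbol\eta$ becomes $-\nabla\log p(\mathbf r)-\mathbf r$. Fourth moments are bounded, so the $L^2$ norms of the conditional means converge too.

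Let $p_K$ be the density of $\mathbf y=K^{-1/2}\sum\mathbf r_x$. Integration by parts shows that the planar counterpart of $(\xi/K)^{1/2}\bar{\boldsymbol\zeta}$ is
$$-\nabla\log p_K(\mathbf y)-\mathbf y .$$
Since $p$ is a Schwartz function, the local central limit theorem holds for $p_K$ and $\nabla p_K$. The expression therefore tends to zero locally uniformly as $K\to\infty$. It is bounded in $L^4$, so it tends to zero in $L^2$. This proves Eq. (4) when $K$ grows slowly enough.

Finally, a redraw moves each spin of a block by $O(K\xi^{-1/2})$. In a bounded region of the $(X,\tau)$ plane, all jumps together satisfy $\xi^{-1}\sum|\Delta\mathbf m_x|=O(\nu K\xi^{-1/2})$ in every $L^p$. We take $\nu K\ll\xi^{1/2}$, so the jumps contribute only vanishing errors to the time-integrated identities below.

### Appendix B: Zero curvature in the limit

We use the Lax matrices of the integrable chain [15] as observables:
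$$L_x=(1+\lambda\hat m_x/\xi)/\alpha,\qquad\alpha^2=1+\lambda^2/4\xi^2,\qquad T_{x,y}=L_x\cdots L_{y+1}.$$
From $\partial_\tau\mathbf m_x=\xi^2(\mathbf J_{x-1}-\mathbf J_x)$ and $\hat u\hat v=-\frac14\mathbf u\cdot\mathbf v+\frac12\widehat{u\times v}$, we obtain exactly
$$\partial_\tau T_{x,y}=\frac{\lambda\xi}{\alpha}\big(T_{x,y+1}\hat J_y-\hat J_xT_{x-1,y}\big)+\frac{\lambda^2}{\alpha^2}\sum_{y<k<x}T_{x,k+1}\hat\Pi_kT_{k-1,y},\tag{B1}$$
$$\boldsymbol\Pi_k=\tfrac12\mathbf J_k\times(\mathbf m_k+\mathbf m_{k+1})=(1-e_k/4)(\mathbf m_{k+1}-\mathbf m_k+\boldsymbol\eta_k).$$
The terms containing $e_k/4$ sum to $O(\xi^{-1/2})$.

*Compactness.* Let $\mathbf A(X,\tau)$ be the primitive in $X$ of $\sum_x\mathbf J_x\delta_{x/\xi}$. By Appendix A, it and the corresponding primitive of $\boldsymbol\eta$ are locally bounded in mean square. The curve
$$\boldsymbol\Gamma(X,\tau)=\int_0^X\mathbf m_\tau\,dX'-\mathbf Q(\tau)$$
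is 1-Lipschitz in $X$, and $\partial_\tau\boldsymbol\Gamma=-\partial_X\mathbf A$ up to vanishing errors. Smoothing in $X$ and using Eq. (A2) shows that $\boldsymbol\Gamma$ is tight for locally uniform convergence, with continuous limits and bounded moments. Since $\langle|\mathbf m_\tau(X)-\mathbf m_\tau(Y)|^2\rangle\le C|X-Y|$, the field is also tight in $L^2_{\rm loc}(dX\,d\tau)$.

By Skorokhod's representation we may assume, along a subsequence, that almost surely $\boldsymbol\Gamma$ converges locally uniformly, $\mathbf m$ strongly in $L^2_{\rm loc}$, and the two primitives weakly in $L^2_{\rm loc}$. Put $\mathbf j=\partial_X\mathbf A$ in the limit. By Eq. (4), the limit of $\boldsymbol\eta$ is zero.

The matrices $T_{x,y}$ converge locally uniformly to the propagator $T_\tau(X,Y)$ of $\partial_X\psi=\lambda\hat m_\tau\psi$. Their spatial difference quotients converge strongly in $L^2_{\rm loc}$. Test Eq. (B1) against a smooth function of $(X,Y,\tau)$ and sum by parts. Each term then pairs a weakly convergent factor with a strongly convergent one. Moreover,
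$$\int_Y^XT(X,X')\,d\hat m(X')\,T(X',Y)=\hat m(X)T(X,Y)-T(X,Y)\hat m(Y),$$
because the derivatives of the two propagators cancel. Hence, in distributions,
$$\partial_\tau T(X,Y)=V(X)T(X,Y)-T(X,Y)V(Y).\tag{B2}$$
The case $X<Y$ follows in the same way from the inverse matrices.

*Construction of $\Psi$.* The functions below are continuous and locally Lipschitz in $X$, with time derivatives in $L^2_\tau H^{-1}_{X,\rm loc}$. For such functions the chain rule holds, by mollification in $X$.

Choose a bump $\varphi\ge0$ of unit mass, so close to a point $X_0$ that $P(Y)=\int\varphi(X)T(X,Y)\,dX$ obeys $\|P(X_0)-1\|\le\frac12$. Let $F=\int\varphi(X)V(X)T(X,X_0)\,dX$, which is locally square integrable in time. Solve the ordinary differential equation $\partial_\tau\Phi=FP(X_0)^{-1}\Phi$. By Eq. (B2), $\Psi(Y,\tau)=P(Y)^{-1}\Phi$ solves Eq. (5).

Normalize $\Psi(0,0)=1$. The ratio of two solutions is constant, so $\Psi$ does not depend on $\varphi$. It is entire in $\lambda$, has unit determinant, and is unitary for real $\lambda$. Define
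$$g_X(\lambda)=\Psi(X,\tau)\Psi(X,0)^{-1}.$$
Grönwall's inequality for $\Phi$, with $X_0=X$, and Eq. (A2) give
$$\sup_X\big\|\log\|g_X(\lambda)\|\big\|_2<\infty .\tag{B3}$$
Expanding Eq. (5) in $\lambda$ gives Sym's formula [16], $\Psi=1+\lambda\hat\Gamma+O(\lambda^2)$. Thus
$$g_0(\lambda)=1-\lambda\hat Q(\tau)+O(\lambda^2).\tag{B4}$$

### Appendix C: Decaying solutions on a Brownian field

As in the treatment of white noise for the KdV equation [17], we describe the rough field through the decaying solutions of its linear problem.

Let $\lambda=a+ib$ with $b>0$. For a solution $\psi$ of Eq. (5), put $B=\log|\psi|^2$, $\mathbf s=\psi^\dagger\boldsymbol\sigma\psi/|\psi|^2$ and $q=\mathbf m\cdot\mathbf s$. Then
$$\partial_XB=bq,\qquad\partial_X\mathbf s=b(\mathbf m-q\mathbf s)+a\,\mathbf m\times\mathbf s,\qquad\partial_\tau B=2a\,\partial_XB-b\,\mathbf j\cdot\mathbf s .\tag{C1}$$
If $\mathbf s$ depends only on the field to its left, Eq. (A1) makes $q$ a diffusion in $X$ with generator
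$$\mathcal A=\tfrac12e^{-2bq}\,\partial_q\,e^{2bq}(1-q^2)\,\partial_q .$$
Its invariant density is proportional to $e^{2bq}$, so $B$ grows at the rate
$$\gamma(b)=b\langle q\rangle=b\coth2b-\tfrac12 .$$
Note that $\gamma=\frac23b^2+O(b^4)$, and $\frac12b^2\le\gamma\le\frac23b^2$ for $b\le1$.

Since $\gamma>0$, Oseledets' theorem provides solutions $\psi^-$ and $\psi^+$, unique up to factors, that decay exponentially at $-\infty$ and $+\infty$ respectively. Their directions at $X$ depend only on the field to the left and to the right of $X$. Write
$$B^\mp(X)-B^\mp(0)=\pm\gamma X+\delta B^\mp(X).$$
The fluctuations have mean zero, and we claim
$$\|\delta B^\pm(X)\|_p\le C_p\min(b,1)\,(1+|X|)^{1/2}.\tag{C2}$$
For $b\le1$ the same bound holds for the supremum over $[-|X|,|X|]$.

To prove this, solve $\mathcal Af=q-\langle q\rangle$ with $f(1)=0$. The solution has $f'=-2k/(1-q^2)$, where
$$k(q)=\frac{1-q}{2b}-\frac{e^{-2bq}-e^{-2b}}{2b\sinh2b}.$$
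The function $k$ is concave and vanishes at $\pm1$, where $|k'|\le2$. So $|f'|\le4$ everywhere. Also $|f'|\le1/b$ for $q\ge0$, and $q<0$ has probability at most $e^{-2b}$. Hence $bf$ and $bf'$ have $L^p$ norms at most $C_p\min(b,1)$. Itô's formula and Burkholder's inequality give Eq. (C2) for $\psi^-$, and reflection gives it for $\psi^+$.

Let $E(X)$ be the matrix with columns $\psi^-/|\psi^-|$ and $\psi^+/|\psi^+|$, and set $\omega=|\det E|=|\mathbf s^--\mathbf s^+|/2$. Given $\mathbf m(X)$, the vectors $\mathbf s^\mp$ are independent, with densities $(2b/\sinh2b)\,e^{\pm2b\,\mathbf m\cdot\mathbf s}$. Therefore, uniformly in $\lambda$ and for $y\le\frac12$,
$$\Pr(\omega<y)\le(2b/\sinh2b)^2e^{4by}y^2\le Cy^2 .\tag{C3}$$
In particular, $\log\omega$ has bounded moments.

We also need two deterministic facts. For $\det G=1$ put $d(G)=2\log\|G\|\ge0$. Suppose $G$ maps the two decaying directions of one field to those of another and multiplies $|\psi^-|^2$ by $e^D$. Then $E'^{-1}GE$ is diagonal with determinant of modulus $\omega/\omega'$, so
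$$|D|\le d(G)\le|D|+2\log(2/\omega\omega').\tag{C4}$$

Let $\Omega_r=\{|\lambda|<r,\ b>0\}$, and let $\operatorname{av}_r$ be the area average over it. Call $U$ *admissible* if it is nonnegative, subharmonic, continuous up to the boundary, and zero on the real axis. An example is $d(G(\lambda))$ for entire $G$ that is unitary at real $\lambda$. The Poisson formula for a half-disc gives
$$U(\lambda)\le C_0\,(b/r)\operatorname{av}_{2r}U\qquad\text{on }\Omega_r .\tag{C5}$$

Statements that hold almost surely for each $\lambda$ are used below, through Fubini's theorem, for almost every $\lambda$ at once.

### Appendix D: Uniqueness of the limit

Fix $\tau$. By construction,
$$T_\tau(X,Y)\,g_Y=g_X\,T_0(X,Y).\tag{D1}$$
By Eq. (B3) and the Borel-Cantelli lemma, $\log\|g_X\|=o(|X|)$ along the integers. Thus $g_X\psi^\pm(X)$ solves the spatial equation at time $\tau$ and still decays. So $g$ maps the decaying directions of $\mathbf m_0$ to those of $\mathbf m_\tau$. Define the flux
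$$h_\lambda=\log\frac{|g_0\psi^-(0)|^2}{|\psi^-(0)|^2}.$$
We claim that
$$\langle h_\lambda\rangle=2a\gamma\tau,\qquad\|h_\lambda-2a\gamma\tau\|_2\le C(1+|\lambda|\tau)^{1/2}.\tag{D2}$$

Integrate the last equation in (C1) over $[0,\tau]$ and against $\varphi_\ell=\varphi(X/\ell)/\ell$, where $\varphi$ is a bump of unit mass and $\ell\ge1$. By Eq. (C2), the left side is $h_\lambda+O(\ell^{1/2})$ in $L^2$. After integration by parts, the first term on the right is $2a\gamma\tau+O(|a|\tau\ell^{-1/2})$. Both errors have mean zero.

For the current term, first replace $\mathbf s^-$ by the direction of the solution started from a fixed vector at $X=-k$. Equation (A2) applies to its lattice version and bounds the term by $Cb\tau\ell^{-1/2}$. This bound passes to the limit by the weak-strong pairing of Appendix B and Fatou's lemma. As $k\to\infty$ the direction tends to $\mathbf s^-$ in probability. By Eq. (C1) its $X$-derivative converges boundedly too, so the pairing with $\partial_X\mathbf A$ converges and the bound survives.

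Taking $\ell\to\infty$ gives the mean in Eq. (D2), and $\ell=1+|\lambda|\tau$ gives the norm.

Call a random triple $(\mathbf m_0,\mathbf m_\tau,g)$ *flat* if it has three properties:

1. Both fields are Brownian.
2. Each $g_X$ is entire, has unit determinant, is unitary for real $\lambda$, equals $1$ at $\lambda=0$, and satisfies Eq. (D1).
3. The map $g$ preserves the decaying directions, and $\|h_\lambda-2a\gamma\tau\|_2\le C'(1+|\lambda|)^{1/2}$ for some $C'$.

Every subsequential limit is flat. By Eq. (C2), flatness is preserved by translations. It is also preserved by global rotations.

**Lemma 1.** Two flat triples with the same $\tau$ and the same $\mathbf m_0$ coincide almost surely.

*Proof.* The argument is modeled on Bennewitz's proof of the Borg-Marchenko theorem [18]. The matrix $G=g_0'g_0^{-1}$ maps the decaying directions of $\mathbf m_\tau$ to those of $\mathbf m'_\tau$, with $D=h'-h$. Equations (C3), (C4) and property 3 give $\langle d(G(\lambda))\rangle\le C(1+|\lambda|)^{1/2}$. By Eq. (C5), $\langle d(G(\lambda))\rangle\le Cb\,r^{-1/2}$ for all large $r$, so $d(G)=0$ in the upper half-plane.

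Since $G(\bar\lambda)^\dagger=G(\lambda)^{-1}$, the entire function $G$ is bounded. Hence $G=G(0)=1$. The same holds at every rational $X$. Equation (D1) then gives $T'_\tau=T_\tau$, and so $\mathbf m'_\tau=\mathbf m_\tau$. ∎

Any two flat laws can be coupled so that they share $\mathbf m_0$ and are conditionally independent given it. By Lemma 1 there is therefore only one flat law, and under it $(\mathbf m_\tau,g)$ is a function of $\mathbf m_0$. By Eq. (B4), so is $\mathbf Q(\tau)$. All subsequential limits agree, jointly in several times, and Theorem 1 follows. The flat law is invariant under translations and rotations.

### Appendix E: Lower bounds from Galilean invariance

The LL equation inherits a Galilean symmetry from the nonlinear Schrödinger equation [19]. It shifts the torsion, whose role in KPZ scaling was proposed in Ref. [20]. For real $v$ and $s\in\{0,\tau\}$, put $X'=X-2vs$ and define
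$$\Psi^v(X,s;\lambda)=\Psi(X',s;v)^{-1}\Psi(X',s;\lambda+v),$$
$$\hat m^v_s(X)=\Psi(X',s;v)^{-1}\,\hat m_s(X')\,\Psi(X',s;v).$$
Then $\partial_X\Psi^v=\lambda\hat m^v\Psi^v$.

Up to a shift and a global rotation, $\mathbf m^v_s$ is $\tilde{\mathbf m}=O^{-1}\mathbf m_s$. Here $\partial_XO=v[\mathbf m]O$, with $[\mathbf m]=\mathbf m\times\cdot$ and $O=1$ at a chosen base point. Since $O$ rotates about $\mathbf m$ itself,
$$d\tilde{\mathbf m}=O^{-1}d\mathbf Z-\tilde{\mathbf m}\,dX ,$$
so $\tilde{\mathbf m}$ is Brownian. After one independent uniform rotation of the whole triple, both boosted fields are Brownian.

Property 2 is immediate. The boosted flux is
$$h^v_\lambda=h_{\lambda+v}-2v\gamma\tau+\delta B^-(-2v\tau),$$
with $\delta B^-$ taken at time $\tau$ and parameter $\lambda+v$. It obeys property 3 by Eqs. (C2) and (D2). So the boosted triple is flat and has the same law as the original.

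A small boost barely changes the length of a block magnetization. Let $I$ have length $\ell\ge1$, with the base point at its left end, and let $v^2\ell\le1$. Inserting $\mathbf m\,dX=d\mathbf Z-d\mathbf m$ gives
$$O-1=v\int[d\mathbf Z]\,O-v\,[\mathbf m]O\,\Big|_{\rm ends}+v^2\int[\mathbf m]^2O\,dX ,$$
so $\|O-1\|_2\le C|v|\ell^{1/2}$ on $I$. In the same way,
$$\int_I(\tilde{\mathbf m}-\mathbf m)\,dX=\int_I(O^{-1}-1)\,d\mathbf Z-(\tilde{\mathbf m}-\mathbf m)\Big|_{\rm ends}$$
has $L^2$ norm at most $C|v|\ell$.

Let $\Delta=\|\mathbf M_\tau(I)-\mathbf M_0(I)\|_2$ and choose $v=-\ell/2\tau$. Consider the sequence
$$|\mathbf M_0(I)|,\quad|\mathbf M^v_0(I)|,\quad|\mathbf M^v_\tau(I)|,\quad|\mathbf M_\tau(I+\ell)|,\quad|\mathbf M_0(I+\ell)| .$$
Successive terms differ in $L^2$ by at most $C|v|\ell$, $\Delta$, $C|v|\ell$ and $\Delta$.

The first and last terms are independent, by the Markov property and rotation invariance. Each has variance at least $c\ell$. This follows from the central limit theorem for large $\ell$, and from positivity and continuity for bounded $\ell$. Therefore
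$$2\Delta\ge c\,\ell^{1/2}-C\ell^2/\tau\qquad(1\le\ell^3\le4\tau^2).$$
Since $1-\mathcal C=\Delta^2/2\langle|\mathbf M_0|^2\rangle$ and $\langle|\mathbf M_0|^2\rangle=2(\ell-1+e^{-\ell})\asymp\ell$, this gives the lower bound in Eq. (7).

Spin conservation and translation invariance give $\Delta\le2\|\mathbf Q\|_2$. Taking $\ell$ to be a small multiple of $\tau^{2/3}$ proves the lower bound in Eq. (6) for large $\tau$. Stationarity gives $\|\mathbf Q(k\tau)\|_2\le k\|\mathbf Q(\tau)\|_2$, which extends it to all $\tau\ge1$.

### Appendix F: Upper bounds from subharmonicity

When $\lambda$ shrinks by a factor $\Lambda$, Eq. (C5) gains a factor $\Lambda^{-1}$. We need a gain better than $\Lambda^{-3/2}$. It comes from a whole family of inequalities, analogous to Kruzhkov's entropy conditions [21].

**Lemma 2.** There is an absolute $C$ such that each $\Lambda\ge8$ has an integer $k_*$ with the following property. Suppose $D$ is real with $\operatorname{av}_1|D|\le1$, and admissible functions $U_k$ satisfy
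$$\operatorname{av}_1\big|\,U_k-|D+kb^2|\,\big|\le1/k_*\qquad\text{for all integers }|k|\le k_* .$$
Then $U_0\le C\Lambda^{-7/4}$ on $\Omega_{1/\Lambda}$.

*Proof.* Take a sequence of counterexamples with $k_*\to\infty$. By Eq. (C5), $U_k\le C(1+|k|)b$ on $\Omega_{1/2}$. Extended by zero to $b<0$, these functions are subharmonic. Along a subsequence they converge in $L^1_{\rm loc}$ to subharmonic limits [22].

Since $4b^2D=|D+b^2|^2-|D-b^2|^2$, the functions $D$ converge in measure. In the limit, $U_k=|D+kb^2|$ almost everywhere for every $k$, and $|D|\le C_1b$.

Where $b>C_1/k$, both $kb^2+D$ and $kb^2-D$ are subharmonic. So $D$ has a locally bounded Laplacian and is continuous for $b>0$. The continuous functions $(\pm D-kb^2)_+$ equal $U_{\mp k}$ wherever they are positive, and are therefore subharmonic.

On the half-circle $|\lambda|=1/3$ they are at most $C_1^2/4k$, and they vanish unless $b<C_1/k$. For $|\lambda|\le1/4$, the Poisson kernel at a boundary point of height $b'$ is at most $Cbb'$. Hence
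$$U_0=|D|\le kb^2+Cb\,k^{-3}.$$
With $k=\lceil\Lambda^{1/4}\rceil$, this is at most $C\Lambda^{-7/4}$ on $\Omega_{2/\Lambda}$. The sub-mean inequality on discs of radius $1/\Lambda$ transfers the bound, with $C$ doubled, to late members of the sequence. This is a contradiction. ∎

Fix $\tau\ge1$. Put $\delta h=h-2a\gamma\tau$ and $\rho(r)=\sup_{\lambda\in\Omega_r}\|\delta h_\lambda\|_2$. We improve Eq. (D2) to
$$\rho(r)\le C(1+\tau r^3)^{1/2},\qquad r\le1 .\tag{F1}$$

*Step 1: comparing two evolutions.* Let $\mathbf m_0'$ equal $\mathbf m_0$ on $X\le0$ and be redrawn on $X>0$. Primes refer to its evolution, and $D=h'-h$. For $\ell>0$ and real $y$, define
$$G_y=T'_\tau(y-\ell,-\ell)\;g'_{-\ell}\;g_{-\ell}^{-1}.$$
Then $d(G_y)$ is admissible. Let
$$\varepsilon_\lambda(L)=1+\sum\Big(\log\frac1{\omega(0)}+\sum_\pm\sup_{|X|\le L}|\delta B^\pm(X)|\Big),$$
where the outer sum runs over $\mathbf m_0,\mathbf m_0',\mathbf m_\tau,\mathbf m_\tau'$. The Wronskian of $\psi^\pm$ is constant, so $\varepsilon_\lambda(L)$ also bounds $\log(1/\omega(X))$ for $|X|\le L$. Write $\varepsilon=\varepsilon_\lambda(\ell+|y|)$.

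On $X\le0$ the two initial fields share $\psi^-$. With solutions normalized at $X=0$, we have there $\psi^+=p\,\psi^-+p'\psi'^+$ with $|p|\le1/\omega'(0)$. At $X=-\ell$ the change of basis $E'^{-1}E$ is therefore upper triangular. Its diagonal entries are $e^{O(\varepsilon)}$ in modulus, and its corner entry is at most $e^{-\gamma\ell+O(\varepsilon)}$.

The matrices $g$, $g'$ and $T'_\tau$ are diagonal in their own bases $E$. So $G_y$ is upper triangular in the bases at its two ends. Up to factors $e^{O(\varepsilon)}$, its diagonal entries have squared moduli $e^{\pm(D+\gamma y)}$, and its corner entry has squared modulus at most $e^{h+h'+\gamma y-2\gamma\ell}$. Thus
$$|D+\gamma y|-C\varepsilon\le d(G_y)\le|D+\gamma y|+2(h-\gamma\ell)_++C\varepsilon .\tag{F2}$$

For $\lambda\in\Omega_r$, $r\le1$, and any *random* $L\ge r^{-2}$, we have
$$\|\varepsilon_\lambda(L)\|_2\le Cr\,\|L\|_2^{1/2}.\tag{F3}$$
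To see this, put $L_0=\|L\|_2$ and $W=\sup_{L'}\varepsilon_\lambda(L')(1+L'/L_0)^{-2/3}$. Summing Eqs. (C2) and (C3) over dyadic $L'$ gives $\|W\|_6\le CrL_0^{1/2}$. Hölder's inequality then gives Eq. (F3).

*Step 2: choosing $\ell$.* Fix $\Lambda\ge8$, $\theta<\frac12$ and $r\le\frac12$. Let $S=\operatorname{av}_{2r}[d(g_0)+d(g_0')]$. By Eqs. (C3)–(C5),
$$|h|+|h'|\le C_0S\,b/r\ \text{ on }\Omega_r,\qquad\|S\|_2\le C\big(1+\tau r^3+\rho(2r)\big).$$
Choose
$$\ell=2r\tau+r^{-2}(1+2C_0S/\theta).$$
Then $h\le\gamma\ell$ wherever $b\ge\theta r$. In the remaining strip, $(h-\gamma\ell)_+\le|\delta h|$, because $\ell\ge2|a|\tau$.

For all $|y|\le k_*\ell$, the averaged error in Eq. (F2) is at most
$$\mathcal E=\operatorname{av}_r\big[2(h-\gamma\ell)_++C\varepsilon_\lambda\big((k_*+1)\ell\big)\big].$$
By Eq. (F3),
$$\|\mathcal E\|_2\le C\theta\rho(r)+C_{\Lambda,\theta}\big(1+\tau r^3+\rho(2r)\big)^{1/2}.$$

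*Step 3: applying Lemma 2.* Put $\mu=\operatorname{av}_r|D|+2k_*\mathcal E$, and note that $|D|\le C_0S\le r^2\ell/4$ on $\Omega_r$. If $\mu>r^2\ell/2$, then $|D|\le2k_*\mathcal E$ directly.

Otherwise, $y_k=3k\mu/2r^2$ satisfies $|y_k|\le k_*\ell$ for $|k|\le k_*$, and $\gamma y_k=k\mu(b/r)^2(1+O(r^2))$. For $r\le r_0(\Lambda)$, Eq. (F2) shows that Lemma 2 applies to $D(r\lambda)/\mu$ and $U_k(\lambda)=d(G_{y_k}(r\lambda))/\mu$. The left inequality in Eq. (F2), with $y=0$, converts its conclusion into a bound on $D$. In both cases,
$$|D|\le C\Lambda^{-7/4}\operatorname{av}_r|D|+C_\Lambda\mathcal E+C\varepsilon_\lambda(\ell)\qquad\text{on }\Omega_{r/\Lambda}.\tag{F4}$$

*Step 4: recursion.* The same estimate holds if the left half of $\mathbf m_0$ is redrawn instead. One then works at $X=+\ell$, where $\psi^+$ is shared, and replaces $h$ by $-h$.

Given $\mathbf m_0(0)$, the two halves are independent, and rotation invariance makes the conditional mean of $h$ equal to $2a\gamma\tau$. The Efron-Stein inequality bounds $\|\delta h\|_2^2$ by half the sum of the two values of $\|D\|_2^2$. Also $\|\operatorname{av}_r|D|\|_2\le2\rho(r)$. So Eq. (F4) gives
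$$\rho(r/\Lambda)\le\big(C\Lambda^{-7/4}+C_\Lambda\theta\big)\rho(2r)+C_{\Lambda,\theta}\big(1+\tau r^3+\rho(2r)\big)^{1/2}.$$
Choose $\Lambda$ large, then $\theta$ small, and apply Young's inequality to the last term. Since $7/4>3/2$, we obtain
$$\rho(r/\Lambda)\le\tfrac12(2\Lambda)^{-3/2}\rho(2r)+C(1+\tau r^3)^{1/2},\qquad r\le r_0 .$$
The ratio $\tilde\rho(r)=\rho(r)(1+\tau r^3)^{-1/2}$ therefore obeys $\tilde\rho(r/\Lambda)\le\frac12\tilde\rho(2r)+C$. By Eq. (D2) it is bounded on $[r_0/\Lambda,1]$, uniformly in $\tau$. Iteration proves Eq. (F1).

Finally, take $r=\tau^{-1/3}/2$. Equations (C3), (C4) and (F1) give $\|\operatorname{av}_{2r}d(g_0)\|_2\le C$. By Eqs. (B4) and (C5),
$$|\mathbf Q(\tau)|=\lim_{b\to0}\frac{d(g_0(ib))}{b}\le\frac{C_0}{r}\operatorname{av}_{2r}d(g_0).$$
Hence $\|\mathbf Q(\tau)\|_2\le C\tau^{1/3}$. Together with $\Delta\le2\|\mathbf Q\|_2$, this gives the upper bounds in Eqs. (6) and (7) and completes the proof of Theorem 2. ∎
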